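\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\pen}{\operatorname{pen}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Round}{\textsc{Round}}
\newcommand{\eps}{\varepsilon}

\title{A Subpolynomial Approximation for Bootstrapping in Circuits}
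\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In fully homomorphic encryption, every ciphertext has a noise level that grows at each AND gate and must never exceed a bound $L$. An expensive operation, bootstrapping, resets the noise. The \emph{bootstrap problem} asks for the fewest bootstrappings with which a given circuit can be evaluated.

Benhamouda, Lepoint, Mathieu and Zhou gave an $L$-approximation algorithm and showed that it is optimal for constant $L$, assuming the Unique Games Conjecture. When $L$ is part of the input, this factor can be polynomial in the size $n$ of the circuit.

We give a deterministic polynomial-time algorithm with approximation factor
\[2^{O\left(\sqrt{\log L\,\cdot\,\log(2\log n/\log L)}\right)}.\]
This is $2^{O(\sqrt{\log n})}$ for every $L$, and it is $L^{o(1)}$ as soon as $L=(\log n)^{\omega(1)}$. The algorithm rounds a four-local Sherali--Adams relaxation. It also achieves the factor $2^{O(\sqrt{\log n})}$ for length-bounded cut, DAG vertex deletion, and the discrete time-cost tradeoff problem with polynomially bounded delays.

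\medskip\noindent
\textbf{Keywords.} circuit, bootstrapping, length-bounded cut, approximation algorithms, Sherali--Adams relaxation, rounding
\end{abstract}

\section{Introduction}

Picture a long computation on encrypted bits. Each multiplication makes its result a little noisier than its inputs, and a result whose noise exceeds $L$ is lost. The output of any gate can be cleaned, but cleaning is costly, so we want to clean as few gates as possible. One can come within a factor $L$ of the optimum, and for constant $L$ one cannot expect more. Does the problem keep getting harder in proportion to $L$ as the noise budget grows?

We show that it does not. For example, for a circuit with $n$ gates and $L=\sqrt n$, the guarantee improves from $\sqrt n$ to $2^{O(\sqrt{\log n})}$.

\subsection{Motivation}

Fully homomorphic encryption~\cite{Gentry} allows a server to evaluate a circuit on encrypted inputs. In the usual simplified model, an XOR gate passes on the larger noise level of its two inputs, an AND gate adds one to it, and bootstrapping brings it back to zero. Bootstrapping is far slower than evaluating a gate, so its placement matters.

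Lepoint and Paillier~\cite{LP} raised the placement question and proposed a heuristic. Paindavoine and Vialla~\cite{PV} solved the case $L=1$ and proved NP-hardness for $L\ge2$. The work closest to ours is that of Benhamouda, Lepoint, Mathieu and Zhou~\cite{BLMZ}. They gave a deterministic $L$-approximation algorithm, whose running time is polynomial in $n$ and $L$. Building on Svensson~\cite{Svensson}, they also showed that the factor $L-\eps$ is NP-hard for every constant $L\geq2$, assuming the Unique Games Conjecture. A proof of that conjecture was announced in 2026~\cite{OpenAI}; our results do not depend on it.

These results settle the case of constant $L$. They leave open what happens when $L$ grows with the circuit, and we know of no earlier algorithm with a factor $o(L)$ in that range.

\subsection{Problem Formulation}

We use the formulation of~\cite{BLMZ}. A circuit is a DAG on $n$ vertices. Inputs are white and have indegree $0$. Gates are blue (XOR) or red (AND) and have indegree $2$. Let $\red(v)$ be $1$ if $v$ is red and $0$ otherwise. Given a set $S$ of \emph{marked} vertices, let $\lev(v)=0$ for white $v$, and otherwise
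\[\lev(v)=\red(v)+\max_{u\to v}\ \lev(u)\cdot\mathbf 1[u\notin S].\]
The set $S$ is \emph{feasible} if $\lev(v)\le L$ for all $v$, and we look for a smallest feasible set. The case $L=1$ is solved and the case $L>n$ is trivial, so we assume $2\le L\le n$.

Our algorithm works on a more general problem.

\begin{definition}[length-bounded cut]
An instance of \emph{LBC} is a directed multigraph $G$ with two nodes $s,t$, integer arc lengths $\ell_e\ge0$, and an integer \emph{target} $\Delta\ge1$. Each arc is \emph{hard} or \emph{soft}, and each soft arc has a cost $c_e\ge0$. The goal is to find a cheapest set $S$ of soft arcs such that $\dist_{G-S}(s,t)\ge\Delta$; we assume that some such set exists. An integer $J$ is a \emph{jump bound} if every soft arc $e$ has a parallel hard arc of length at most $\ell_e+J$.
\end{definition}

Adding hard arcs of length $\Delta$ does not change the problem, so one can always take $J=\Delta$. For the bootstrap problem we will have $J=L$. We write $\OPT$ for the optimal value, $\log$ for the binary logarithm, and $z_+=\max(z,0)$.

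\subsection{Results}

For $2\le J\le N$, let
\[\rho(J,N)=\sqrt{\log J\cdot\log\frac{2\log N}{\log J}}\,.\]
Since $\log y\le y$, we have $\rho(J,N)\le\sqrt{2\log N}$.

\begin{theorem}[bootstrap problem]\label{thm:boot}
The bootstrap problem, with $L$ part of the input, has a deterministic polynomial-time algorithm with approximation factor $\min\{L,\,2^{O(\rho(L,n))}\}$. In particular, the factor is $2^{O(\sqrt{\log n})}$ for every $L$, and it is at most $L^{\eps}$ whenever $L\ge(2\log n)^{C/\eps^2}$, where $C$ is an absolute constant.
\end{theorem}

\begin{theorem}[length-bounded cut]\label{thm:lbc}
Consider LBC instances with at most $N$ nodes and $N$ arcs, target $\Delta\le N$, and a jump bound $2\le J\le N$. There is a deterministic algorithm, polynomial in $N$ and in the input size, with approximation factor $(\log N)^{O(1)}\cdot2^{O(\rho(J,N))}$.
\end{theorem}

\begin{corollary}[other problems]\label{cor:apps}
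On inputs of size $n$, each of the following problems has a deterministic polynomial-time $2^{O(\sqrt{\log n})}$-approximation algorithm:
\begin{enumerate}
\item edge or vertex length-bounded cut, in directed or undirected graphs, with polynomially bounded integer lengths;
\item DAG vertex deletion;
\item the deadline version of the discrete time-cost tradeoff problem, with polynomially bounded integer delays.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:lbc} is proved in Section~\ref{sec:approx}. Theorem~\ref{thm:boot} and Corollary~\ref{cor:apps} are derived from it in Section~\ref{sec:red}.

\medskip
The linear program of~\cite{BLMZ} has one constraint per path, and no rounding of it can give Theorem~\ref{thm:boot}. Indeed, apply the reduction from DAG vertex deletion in~\cite{BLMZ} to the transitive tournament on $2L$ vertices. The circuit has size $O(L^2)$ and optimum $L+1$, but weight $1/L$ on each tournament vertex is a fractional solution of value $2$. We use instead a Sherali--Adams relaxation~\cite{SA} over distance labels. It describes random labels $f_v$, of which any four have a joint distribution. We want one labeling $F$ that grows slowly along hard arcs and increases along few soft arcs.

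A first attempt is to round the means $\E f_v$ at random thresholds, in the spirit of~\cite{BLMZ}. This loses the factor $J$ again: a jump of size $J$ that has probability $x$ moves the mean by $Jx$. A second attempt is to sample the labels, but they have no global distribution to sample from.

Our approach is to measure $f_v$ relative to the label of a nearby \emph{root} $r$. We split $f_v-f_r$ into a \emph{small part}, truncated at some height, and a \emph{large part}, the excess over that height. The small part has smaller jumps than $f$. The large part has the same jumps as $f$, but near $r$ it is rarely significant, so its mean changes very slowly along hard arcs. We can therefore afford to pass it through a staircase function with steep steps. The staircase is flat almost everywhere, and so it erases most increases along soft arcs. We round both parts recursively and combine the different roots by taking a minimum.

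Each recursive call divides either the jump size or the slope by a parameter $\Lambda$. After $d\approx\log_\Lambda J$ calls of the first kind, or $m\approx\log_\Lambda N$ calls of the second kind, rounding is easy. We make every call almost lossless, so the total loss is governed by $\Lambda$ and by the number $\binom{m+d}{d}$ of branches. Balancing the two gives the bound.

\subsection{Discussion of the Model}

\paragraph{Dependence on $n$.} By the hardness result of~\cite{BLMZ}, a factor below $L$ cannot be expected for constant $L$, so some dependence on $n$ is necessary. Conversely, Theorem~\ref{thm:boot} shows that this hardness does not extend to $L\ge(\log n)^{C'}$ for a large constant $C'$, unless $\mathrm P=\mathrm{NP}$.

\paragraph{What remains open.} The natural goal is a factor $(\log n)^{O(1)}$ for all $L$. We neither achieve it nor rule it out. The obstacle in our method is that one jump may be charged to both recursive calls, which produces the binomial coefficient.

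\paragraph{Practical parameters.} The result is asymptotic. The linear program is large and we have not optimized the logarithmic factors, so we claim no gain for the values of $L$ used in current implementations.

\subsection{Other Related Work}

For length-bounded cut with unit lengths, Baier et al.~\cite{Baier} obtained the factors $O(\sqrt n)$ for vertex cuts and $O(n^{2/3})$ for edge cuts. Chlamt\'a\v{c} and Kolman~\cite{CK} improved the constant in the factor that is linear in the length bound. Lee~\cite{Lee} ruled out constant factors under the Unique Games Conjecture.

DAG vertex deletion~\cite{PRS,Svensson} asks for the fewest vertices that meet all paths with $L$ vertices in a DAG. Blocki and Zhou~\cite{BZ} discuss its approximability for large $L$, in connection with pebbling. For the time-cost tradeoff problem, Skutella~\cite{Skutella} obtained a factor equal to the largest delay, and Daboul, Held and Vygen~\cite{DHV} a factor equal to half the depth. To our knowledge, no subpolynomial factor was known for any of the problems in Corollary~\ref{cor:apps}.

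We borrow two standard tools. Our random shifts, and the proof of Lemma~\ref{lem:shifts}, are a discrete version of the exponential shifts of Miller, Peng and Xu~\cite{MPX}. Our outer loop uses reduced lengths, as in Edmonds and Karp~\cite{EK}.

\section{Approximation Algorithm}\label{sec:approx}

We describe the algorithm for Theorem~\ref{thm:lbc} in Section~\ref{sec:algo} and analyze it in Section~\ref{sec:analysis}. Some of its choices are justified by averaging; Section~\ref{sec:derand} shows how to make them deterministically.

\subsection{Algorithm}\label{sec:algo}

If deleting the soft arcs of cost zero is feasible, we are done. Otherwise we try each possible value $c^*>0$ of the largest cost in an optimal solution. We make all costlier arcs hard, discard the guess if the instance becomes infeasible, and divide the costs by $c^*$. At the end we keep the best solution. So we may assume that
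\[c_e\le1\le\OPT\qquad\text{for all soft arcs }e.\]

An instance is \emph{normal} if all its soft arcs have length $0$. To normalize, replace each soft arc $e=(u,v)$ by a hard arc $(u,z_e)$ of length $\ell_e$, a soft arc $(z_e,v)$ of length $0$ and cost $c_e$, and a hard arc $(z_e,v)$ of length $J$, where $z_e$ is a new node. The last arc creates no shortcut, because $e$ has a parallel hard arc of length at most $\ell_e+J$. So the problem and the jump bound are unchanged. We multiply $N$ by a constant, so that it also bounds the size of normalized instances and exceeds a suitable absolute constant.

Algorithm~\ref{alg:main} works in rounds, each of which closes part of the remaining gap between $\dist(s,t)$ and $\Delta$. In the rest of this subsection we describe one round, and $V,\ell,\Delta$ refer to the normalized residual instance of that round.

\begin{algorithm}[t]
\caption{Approximation algorithm for LBC}\label{alg:main}
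\begin{algorithmic}[1]
\State $S\gets\emptyset$
\While{$\dist_{G-S}(s,t)<\Delta$}
\State Let $\pi(v)=\min\{\Delta,\dist_{G-S}(s,v)\}$. The \emph{residual instance} is $G-S$ with target $\Delta-\pi(t)$, in which each arc $e=(u,v)$ has length $\ell_e+\pi(u)-\pi(v)\ge0$. Normalize it.
\State Solve the relaxation of this instance, and let $F\gets\Round_{m,d}(V,\,f,\,v\mapsto\E f_v)$.
\State Add to $S$ the soft arcs $(u,v)$ of this instance with $F(v)>F(u)$.
\EndWhile
\State \Return $S$
\end{algorithmic}
\end{algorithm}

\paragraph{Relaxation.} For every $Q\subseteq V$ with $|Q|\le4$, the linear program has a probability distribution on labelings $f\colon Q\to\{0,\dots,\Delta\}$. These distributions must agree on common marginals. With probability one they must satisfy $f_s=0$, $f_t=\Delta$, and $f_v\le f_u+\ell_e$ for each hard arc $e=(u,v)$. The objective is
\[\min\sum_{e=(u,v)\text{ soft}}c_e\Pr[f_v>f_u].\]
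The program has size polynomial in $N$. It is a relaxation, since a feasible set gives a feasible labeling: the distances from $s$ after deletion, truncated at $\Delta$. Every expectation below, and every pointwise inequality that we integrate, involves at most four labels.

Fix an optimal solution. For a soft arc $e=(u,v)$ and for a node $u$, let
\[x_e=\frac1N+\Pr[f_v>f_u],\qquad \nu(u)=\frac1N+\sum_{e\text{ soft, leaving }u}c_ex_e,\]
and let $\nu(U)=\sum_{u\in U}\nu(u)$.

\paragraph{Parameters.} Let $\rho=\rho(J,N)$ and
\[P=\lceil10\log N\rceil,\qquad \Lambda=\max\{P^3,2^{\lceil\rho\rceil}\},\qquad m=\lceil\log_\Lambda N\rceil.\]
As $N$ is large, $P\ge30$ and $\Lambda\le N$. Let $d\ge0$ be the least integer with $\Lambda^{d+1}\ge\min\{J,\Delta\}$. For $0\le i\le m$ and $0\le j\le d$, let
\[\lambda_i=\Lambda^{i-m},\qquad D_j=\Lambda^{j+1},\qquad w_{i,j}=\frac{\lambda_i\Lambda^{j-1}}{P^2},\qquad \kappa_i=1+(m-i)P^3\le P^4.\]
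Here $\lambda_i$ is a slope, $D_j$ a jump size, and $w_{i,j}$ an accuracy. The truncation heights are $B_j=D_j$ for $j<d$, and $B_d=\infty$.

\begin{definition}[view]
A \emph{view} is a family $X=(X_v)_{v\in V}$ of the form $X_v=g(f_v,f_p)$, where $p$ is a fixed node and $0\le g(y+1,z)-g(y,z)\le1$ for all integers $y,z$. Thus $(X_v-X_u)_+\le(f_v-f_u)_+$. We define
\[\delta^X_j(u,v)=\E\min\{B_j,(X_v-X_u)_+\}.\]
\end{definition}

The labels $f$ themselves form a view. The facts stated in this section are elementary, and their proofs are in Appendix~\ref{app:facts}.

\begin{fact}\label{fact:delta}
For every view $X$, the function $\delta^X_j$ satisfies the triangle inequality, and $\delta^X_j(u,v)\le D_jx_e$ for every soft arc $e=(u,v)$.
\end{fact}

An arc is \emph{in} a set $U$ if both its endpoints are in $U$.

\begin{definition}[task]\label{def:task}
A \emph{task of type $(i,j)$} is a triple $(U,X,\Phi)$, where $\emptyset\ne U\subseteq V$, $X$ is a view, and $\Phi\colon U\to\mathbb R$, such that
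\begin{enumerate}
\item[(T1)] $\E(X_v-X_u)_+\le\lambda_i\ell_e$ for every hard arc $e=(u,v)$ in $U$;
\item[(T2)] $\Phi(v)-\Phi(u)\le\delta^X_j(u,v)$ for all $u,v\in U$.
\end{enumerate}
\end{definition}

Given a task, $\Round$ looks for a function close to $\Phi$ that increases along few soft arcs. We also need to control the size of these increases. For $F\colon U\to\mathbb R$, let
\[\cost_{i,j}(F)=\sum_{e=(u,v)\text{ soft, in }U}c_e\,\pen_{i,j}\bigl(F(v)-F(u)\bigr),\qquad
\pen_{i,j}(z)=\begin{cases}w_{i,j}+\kappa_iz&\text{if }z>0,\\0&\text{if }z\le0.\end{cases}\]

\paragraph{Two auxiliary functions.} Fix a type $(i,j)$, and write $\lambda=\lambda_i$ and $w=w_{i,j}$. For $i,j\ge1$, let $\sigma=w/P^3$ and $\beta=\Lambda^j/P$. Note that
\begin{equation}\label{eq:par}
w_{i-1,j}=w_{i,j-1}=w/\Lambda\le\sigma,\qquad B_{j-1}=P\beta,\qquad Pw/\beta=\lambda/\Lambda.
\end{equation}
The first function is a version of $z_+$ with an exponential tail. For integers $z$, let
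\[\varphi(z)=\beta(1+1/\beta)^z\quad\text{if }z\le0,\qquad\varphi(z)=\beta+z\quad\text{if }z\ge0.\]
The second is a staircase with offset $\theta\in[0,\sigma)$. Writing $z=\theta+\sigma(k+y)$ with $k$ an integer and $0\le y<1$, let
\[\St_\theta(z)=\theta+\sigma\bigl(k+\min\{1,\Lambda y\}\bigr).\]

\begin{fact}\label{fact:phi}
For all integers $z$ and $\ell\ge0$, we have $\varphi(z)\ge z_+$, $\ 0\le\varphi(z+1)-\varphi(z)\le1$, and $\varphi(z+\ell)\le e^{\ell/\beta}\varphi(z)$. Moreover, $\varphi(-B_{j-1})\le\sigma/2$.
\end{fact}

\begin{fact}\label{fact:stair}
The function $\St_\theta$ is nondecreasing and $\Lambda$-Lipschitz, and $|\St_\theta(z)-z|\le\sigma$. For $\theta$ uniform in $[0,\sigma)$ and all reals $y,z$,
\[\E_\theta\,\pen_{i,j}\bigl(\St_\theta(z)-\St_\theta(y)\bigr)\le\pen_{i-1,j}(z-y).\]
\end{fact}

The rounding procedure is Algorithm~\ref{alg:round}. There, $a_r$ is the small part and $b_r$ the large part relative to the root $r$. The extra weight $1/P$ on $b_r$ ensures that a root is used only where its large part is small.

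\begin{algorithm}[t]
\caption{$\Round_{i,j}(U,X,\Phi)$}\label{alg:round}
\begin{algorithmic}[1]
\State If $i=0$, \Return $\Phi$.
\State If $j=0$, \Return $F(v)=\theta+w\lceil(\Phi(v)-\theta)/w\rceil$, with $\theta\in[0,w)$ minimizing $\cost_{i,0}(F)$.\label{line:grid}
\State For each $r\in U$, define the view $X^r_v=\min\{B_j,\ \varphi(f_v-f_r-B_{j-1})\}$, and for $v\in U$ let
\[a_r(v)=\delta^X_{j-1}(r,v),\qquad b_r(v)=\E X^r_v,\qquad \Gamma_r(v)=\Phi(r)+a_r(v)+(1+\tfrac1P)\,b_r(v).\]
\State Choose shifts $\xi_r\in[0,13w/P]$ such that $\sum_{r\in U}\nu(W_r)\le(1+\frac4P)\,\nu(U)$, where\label{line:shifts}
\[\Gamma^*(v)=\min_{r\in U}\bigl(\Gamma_r(v)-\xi_r\bigr),\qquad W_r=\{v\in U:\ \Gamma_r(v)-\xi_r\le\Gamma^*(v)+13\sigma\}.\]
\For{each $r\in U$ with $W_r\neq\emptyset$}
\State $\hat a_r\gets\Round_{i,j-1}(W_r,X,a_r)$
\State $\hat b_r\gets\Round_{i-1,j}(W_r,X^r,b_r)$
\State $\bar b_r\gets\St_\theta\circ\,\hat b_r$, with $\theta\in[0,\sigma)$ minimizing $\cost_{i,j}(\bar b_r)$\label{line:stair}
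\State $\hat\Gamma_r\gets\Phi(r)+\hat a_r+(1+\frac1P)\,\bar b_r$
\EndFor
\State \Return $F(v)=\min\{\hat\Gamma_r(v)-\xi_r:\ r\in U,\ v\in W_r\}$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}\label{sec:analysis}

Let $\gamma=1+6/P\ge(1+4/P)(1+1/P)$, and let $T(i,j)=\gamma^{i+j}\bigl(2\binom{i+j}{j}-1\bigr)\ge1$. By Pascal's rule, for $i,j\ge1$,
\begin{equation}\label{eq:T}
T(i,j)\ge1+\gamma\bigl(T(i,j-1)+T(i-1,j)\bigr).
\end{equation}

\begin{fact}\label{fact:T}
$T(m,d)\le\bar T:=7\cdot2^{4\rho}$.
\end{fact}

The next lemma is the heart of the proof.

\begin{lemma}\label{lem:round}
For every task $(U,X,\Phi)$ of type $(i,j)$, the function $F=\Round_{i,j}(U,X,\Phi)$ satisfies:
\begin{enumerate}
\item[(a)] $|F(v)-\Phi(v)|\le w_{i,j}$ for all $v\in U$;
\item[(b)] $F(v)-F(u)\le3P^3\,T(i,j)\,\lambda_i\ell_e$ for every hard arc $e=(u,v)$ in $U$;
\item[(c)] $\cost_{i,j}(F)\le4P^7\,T(i,j)\,D_j\,\nu(U)$.
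\end{enumerate}
\end{lemma}

We first use the lemma to analyze Algorithm~\ref{alg:main}, and then prove it.

\paragraph{Analysis of Correctness.} In a residual instance, the length of every $s$--$t$ path is its original length minus $\pi(t)$, and $J$ is still a jump bound. So its target $\Delta'=\Delta-\pi(t)$ is the remaining gap, and its optimum is at most $\OPT$.

The triple $(V,f,v\mapsto\E f_v)$ is a task of type $(m,d)$, because $\lambda_m=1$ and $B_d=\infty$. By the choice of $d$ we have $\Lambda^d\le\Delta'$, and so $w_{m,d}\le\Delta'/4$. Hence (a) gives $F(t)-F(s)\ge\Delta'/2$. Let $K=3P^3\bar T$. By (b), $F$ increases by at most $K\ell_e$ along a hard arc $e$, and it does not increase along the soft arcs that we keep. Therefore every surviving $s$--$t$ path has residual length at least $\Delta'/(2K)$.

So each round multiplies the gap by at most $1-1/(2K)$. The gap is an integer and is at most $N$ at the start. Thus the algorithm stops, with a feasible solution, after at most $2K\ln N+1$ rounds.

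\paragraph{Analysis of Quality of Approximation.} In each round, $\nu(V)\le\OPT+2\le3\,\OPT$. Each deleted arc $e$ contributes at least $c_ew_{m,d}$ to $\cost_{m,d}(F)$, and $D_d/w_{m,d}=\Lambda^2P^2$. By (c), the round costs at most $12P^9\Lambda^2\bar T\cdot\OPT$. Multiplying by the number of rounds, the approximation factor is
\[O(P^{13}\Lambda^2\bar T^2)=O(P^{19}\,2^{10\rho}),\]
as claimed in Theorem~\ref{thm:lbc}.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We use induction on $i+j$. For an arc $e=(u,v)$ in $U$, let $\spn(e)=\lambda\ell_e$ if $e$ is hard and $\spn(e)=D_jx_e$ if $e$ is soft. By (T1), (T2) and Fact~\ref{fact:delta},
\begin{equation}\label{eq:span}
\Phi(v)-\Phi(u)\le\delta^X_j(u,v)\le\spn(e).
\end{equation}

\emph{Base cases.} If $i=0$, then $F=\Phi$, so (a) and (b) hold. For a soft arc $e$ we have $\lambda_0\le1/N\le x_e$, and hence $w\le\spn(e)$. Its penalty is therefore at most $(1+\kappa_0)\spn(e)$, which gives (c).

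If $i\ge1$ and $j=0$, then $F$ is $\Phi$ rounded up to a grid of spacing $w\le\lambda$, so (a) holds. Along a hard arc of length $0$, neither $\Phi$ nor $F$ increases. Along a hard arc of length $\ell\ge1$, the function $F$ increases by at most $\lambda\ell+w\le2\lambda\ell$. This gives (b). Now let $\theta$ be uniform in $[0,w)$, and consider a soft arc along which $\Phi$ increases by $z>0$. Then $F$ increases with probability at most $z/w$, and its expected increase is $z$. The expected penalty is at most $(1+\kappa_i)z$, so the best $\theta$ satisfies (c).

From now on, $i,j\ge1$.

\emph{Step 1: the two parts bound $\Phi$.} Let $r,v\in U$ and $y=(X_v-X_r)_+\le(f_v-f_r)_+$. Since $\varphi(z)\ge z_+$, we have pointwise
\[\min\{B_j,y\}\le\min\{B_{j-1},y\}+\min\{B_j,(y-B_{j-1})_+\}\le\min\{B_{j-1},y\}+X^r_v.\]
Taking expectations and using (T2) gives $\Phi(v)\le\Phi(r)+a_r(v)+b_r(v)$, that is,
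\begin{equation}\label{eq:lower}
\Gamma_r(v)\ge\Phi(v)+b_r(v)/P.
\end{equation}
For $r=v$, we have $a_v(v)=0$ and $b_v(v)\le\sigma/2$ by Fact~\ref{fact:phi}. So $\Gamma_v(v)\le\Phi(v)+\sigma$. Together these give
\begin{equation}\label{eq:star}
\Phi(v)-13w/P\le\Gamma^*(v)\le\Phi(v)+\sigma.
\end{equation}
If $v\in W_r$, then $\Gamma_r(v)\le\Phi(v)+14\sigma+\xi_r\le\Phi(v)+w$. By \eqref{eq:lower},
\begin{equation}\label{eq:b}
b_r(v)\le Pw\qquad\text{for all }v\in W_r.
\end{equation}

\emph{Step 2: the recursive calls are on tasks.} The triple $(W_r,X,a_r)$ inherits (T1). It satisfies (T2) for type $(i,j-1)$ by the triangle inequality.

Next consider $(W_r,X^r,b_r)$. By Fact~\ref{fact:phi}, $X^r$ is a view. Since $0\le X^r_v\le B_j$ for all $v$, we have
\begin{equation}\label{eq:bT2}
b_r(v)-b_r(u)\le\E(X^r_v-X^r_u)_+=\delta^{X^r}_j(u,v)\qquad\text{for all }u,v\in U,
\end{equation}
which gives (T2). For a hard arc $e=(u,v)$, we have $f_v\le f_u+\ell_e$, so Fact~\ref{fact:phi} gives, pointwise,
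\begin{equation}\label{eq:mult}
X^r_v\le e^{\ell_e/\beta}X^r_u.
\end{equation}
Hence $(X^r_v-X^r_u)_+\le(1-e^{-\ell_e/\beta})X^r_v\le(\ell_e/\beta)X^r_v$. If $e$ is in $W_r$, then \eqref{eq:b} and \eqref{eq:par} give
\[\E(X^r_v-X^r_u)_+\le\ell_e\,Pw/\beta=\lambda_{i-1}\ell_e.\]
This is (T1) for type $(i-1,j)$. So the induction hypothesis applies to both calls.

\emph{Step 3: proof of (a).} By induction, \eqref{eq:par} and Fact~\ref{fact:stair}, on $W_r$ we have $|\hat a_r-a_r|\le\sigma$ and $|\bar b_r-b_r|\le2\sigma$. Therefore $|\hat\Gamma_r-\Gamma_r|\le5\sigma$ on $W_r$. A root $r$ that attains $\Gamma^*(v)$ has $v\in W_r$, so
\begin{equation}\label{eq:F}
|F(v)-\Gamma^*(v)|\le5\sigma.
\end{equation}
With \eqref{eq:star}, this gives $|F(v)-\Phi(v)|\le13w/P+6\sigma\le w$.

\emph{Step 4: long and short arcs.} Call an arc $e=(u,v)$ in $U$ \emph{long} if $\spn(e)>\sigma$, and \emph{short} otherwise. For a long arc, $w\le P^3\spn(e)$, so (a) and \eqref{eq:span} give
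\begin{equation}\label{eq:long}
F(v)-F(u)\le\spn(e)+2w\le3P^3\spn(e).
\end{equation}
For a short arc, let $r$ attain the minimum that defines $F(u)$; in particular $u\in W_r$. We claim that either $F(v)\le F(u)$, or
\begin{equation}\label{eq:short}
v\in W_r\quad\text{and}\quad F(v)-F(u)\le\bigl(\hat a_r(v)-\hat a_r(u)\bigr)+(1+\tfrac1P)\bigl(\bar b_r(v)-\bar b_r(u)\bigr).
\end{equation}
If $v\in W_r$, then \eqref{eq:short} follows from the definition of $F$. So suppose that $v\notin W_r$.

First, $a_r(v)-a_r(u)\le\delta^X_{j-1}(u,v)\le\delta^X_j(u,v)\le\sigma$. Second, $b_r(v)-b_r(u)\le\sigma$. For a soft arc, this follows from \eqref{eq:bT2} and Fact~\ref{fact:delta}. For a hard arc, $\ell_e\le\sigma/\lambda\le\beta$, so \eqref{eq:mult}, \eqref{eq:b} and \eqref{eq:par} give
\[b_r(v)-b_r(u)\le(e^{\ell_e/\beta}-1)\,b_r(u)\le2\ell_e\,Pw/\beta=2\lambda\ell_e/\Lambda\le\sigma.\]
Hence $\Gamma_r(v)\le\Gamma_r(u)+3\sigma$. Using \eqref{eq:F} and $v\notin W_r$,
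\[F(v)\le\Gamma^*(v)+5\sigma<\Gamma_r(v)-\xi_r-8\sigma\le\Gamma_r(u)-\xi_r-5\sigma\le\hat\Gamma_r(u)-\xi_r=F(u).\]
This proves the claim.

\emph{Step 5: proof of (b).} Long arcs are handled by \eqref{eq:long}. For a short hard arc along which $F$ increases, apply \eqref{eq:short}. The staircase is nondecreasing and $\Lambda$-Lipschitz, and $\Lambda\lambda_{i-1}=\lambda$. So, by induction and \eqref{eq:T},
\[F(v)-F(u)\le3P^3\bigl(T(i,j-1)+(1+\tfrac1P)\,T(i-1,j)\bigr)\lambda\ell_e\le3P^3\,T(i,j)\,\lambda\ell_e.\]

\emph{Step 6: proof of (c).} By \eqref{eq:long}, a long soft arc has penalty at most $w+3\kappa_iP^3\spn(e)\le4P^7D_jx_e$. So the long arcs contribute at most $4P^7D_j\nu(U)$ to the cost.

The function $\pen_{i,j}$ is nondecreasing and subadditive, and $\pen_{i,j}(\alpha z)\le\alpha\pen_{i,j}(z)$ for $\alpha\ge1$. By \eqref{eq:short}, the short arcs therefore contribute at most
\[\sum_{r:\,W_r\ne\emptyset}\Bigl(\cost_{i,j}(\hat a_r)+(1+\tfrac1P)\cost_{i,j}(\bar b_r)\Bigr).\]
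We have $\pen_{i,j}\le\Lambda\pen_{i,j-1}$ and $\Lambda D_{j-1}=D_j$. By induction,
\[\cost_{i,j}(\hat a_r)\le\Lambda\cost_{i,j-1}(\hat a_r)\le4P^7\,T(i,j-1)\,D_j\,\nu(W_r).\]
By Fact~\ref{fact:stair}, the choice of $\theta$, and induction,
\[\cost_{i,j}(\bar b_r)\le\cost_{i-1,j}(\hat b_r)\le4P^7\,T(i-1,j)\,D_j\,\nu(W_r).\]
Finally, $\sum_r\nu(W_r)\le(1+4/P)\nu(U)$. Adding everything up,
\[\cost_{i,j}(F)\le4P^7D_j\,\nu(U)\Bigl(1+\gamma\bigl(T(i,j-1)+T(i-1,j)\bigr)\Bigr),\]
and (c) follows from \eqref{eq:T}.
\end{proof}

\paragraph{Analysis of Running Time.} Consider a call of type $(i,j)$ on a set $U$. By Line~\ref{line:shifts} and \eqref{eq:T}, the weights $\nu$ of the domains of this call and of all its descendants sum to at most $T(i,j)\nu(U)$. Every domain has weight at least $1/N$, and $\nu(V)\le N+2$. So a round makes $O(N^2\bar T)$ calls. This number and the number of rounds are polynomial in $N$.

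All numbers are rational. Each function $\Phi$ is computed directly from the solution of the linear program and from values of $\varphi$, and these have a common denominator of polynomial bit size. Each level of the recursion multiplies the common denominator of the outputs by at most a power of $P\Lambda$ with exponent $O(\log N)$. So all numbers have polynomial bit size. It remains to implement Lines~\ref{line:grid}, \ref{line:shifts} and~\ref{line:stair} of Algorithm~\ref{alg:round}.

\subsection{Derandomization}\label{sec:derand}

\begin{lemma}\label{lem:shifts}
Shifts as required in Line~\ref{line:shifts} exist and can be found in deterministic polynomial time.
\end{lemma}

\begin{proof}
Let $q=1-1/P$, and let $(g_r)_{r\in U}$ be independent integer random variables with $\Pr[g_r\ge k]=q^k$ for $k\ge0$. First take $\xi_r=13\sigma g_r$. Fix $v$ and $r$, and condition on all variables other than $g_r$. The event $v\in W_r$ has the form $g_r\ge k$ for some $k\ge0$. If $g_r\ge k+2$, then $r$ is the unique root that attains $\Gamma^*(v)$. Hence
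\[\Pr[v\in W_r]\le q^{-2}\Pr[r\text{ is the unique root that attains }\Gamma^*(v)].\]
Summing over $r$, the expected number of sets $W_r$ that contain $v$ is at most $q^{-2}\le1+3/P$.

Now truncate, taking $\xi_r=13\sigma\min\{g_r,P^2\}\le13w/P$. This changes some shift with probability at most $Ne^{-P}$, so the expectation grows by at most $N^2e^{-P}\le1/P$. Thus $\E\sum_r\nu(W_r)\le(1+4/P)\nu(U)$.

Each shift takes $P^2+1$ values. Given $\xi_r$, the probability that $v\in W_r$ is a product over the other roots. So the expectation can be computed in polynomial time, also after some shifts have been fixed. The method of conditional expectations finishes the proof.
\end{proof}

In Line~\ref{line:grid}, the cost is a periodic, right-continuous step function of $\theta$ that changes only at the values $\Phi(v)\bmod w$. We try all of them. In Line~\ref{line:stair}, the cost is periodic and lower semicontinuous in $\theta$. It is linear between consecutive points of the form $\hat b_r(v)\bmod\sigma$ or $(\hat b_r(v)-\sigma/\Lambda)\bmod\sigma$. Its minimum is therefore attained at one of these points, and again we try all of them. This completes the proof of Theorem~\ref{thm:lbc}.

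\section{Reductions}\label{sec:red}

We now derive Theorem~\ref{thm:boot} and Corollary~\ref{cor:apps}. We use the following characterization~\cite[Section~2.1]{BLMZ}: a set of marked vertices is infeasible if and only if some path that begins and ends at red vertices contains exactly $L+1$ red vertices and has no marked vertex before its last one.

Given a circuit, let $h(v)$ be the largest number of red vertices on a path that ends at $v$, and let $h^*=\max_vh(v)$. If $h^*\le L$, the empty set is optimal. Otherwise we build an LBC instance with target $\Delta=h^*-L$. Its nodes are $s$, $t$, and two nodes $v^-,v^+$ for each vertex $v$, which stand for the output of $v$ before and after a possible bootstrapping. Its arcs are:
\begin{itemize}
\item for each edge $u\to v$, a hard arc $(u^+,v^-)$ of length $h(v)-h(u)-\red(v)\ge0$;
\item for each $v$, a soft arc $(v^-,v^+)$ of length $0$ and cost $1$, and a parallel hard arc of length $L$;
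\item for each $v$, a hard arc $(s,v^+)$ of length $h(v)$ and a hard arc $(v^-,t)$ of length $h^*-h(v)$.
\end{itemize}

\begin{lemma}\label{lem:red}
A set $S$ of vertices is feasible for the bootstrap problem if and only if deleting the soft arcs $(v^-,v^+)$ for $v\in S$ is feasible for this LBC instance.
\end{lemma}

\begin{proof}
Suppose that $S$ is feasible. Let $f_s=0$, $f_t=\Delta$, and
\[f_{v^-}=h(v)-\lev(v),\qquad f_{v^+}=h(v)-\lev(v)\cdot\mathbf 1[v\notin S].\]
Along every remaining arc, $f$ increases by at most the length of the arc. For the arcs $(u^+,v^-)$, this is the recurrence for $\lev$. For a remaining soft arc, $f$ does not change. For all other arcs, it follows from $0\le\lev(v)\le L$. Hence $\dist(s,t)\ge\Delta$.

Conversely, suppose that $S$ is infeasible. Take a path $v_1\dots v_k$ as in the characterization above, and a predecessor $v_0$ of the red vertex $v_1$. The path $s,v_0^+,v_1^-,v_1^+,\dots,v_{k-1}^+,v_k^-,t$, through the soft arcs, survives the deletion. Its length telescopes to $h^*-(L+1)<\Delta$.
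\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boot}]
The LBC instance has $N=O(n)$ and jump bound $L$. Theorem~\ref{thm:lbc} gives the factor $(\log n)^{O(1)}2^{O(\rho)}$, where now $\rho=\rho(L,n)$. We also run the $L$-approximation algorithm of~\cite{BLMZ} and return the better solution. It remains to absorb the logarithmic factor.

If $L\le\log n$, then $2\log n/\log L\ge2L/\log L\ge\sqrt L$. So $\log L\le\sqrt2\,\rho$, and the factor $L$ is already $2^{O(\rho)}$. If $L\ge\log n$, note that $\rho^2$ is a concave function of $\log L\in[\log\log n,\log n]$, and that it is $\Omega((\log\log n)^2)$ at both endpoints. So $\log n=2^{O(\rho)}$.

The two special cases follow from $\rho\le\sqrt{2\log n}$ and $\rho^2\le\log L\cdot\log(2\log n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
(1) Directed edge cuts are a special case of LBC, with $J=\max\{2,\Delta\}$. An undirected edge $\{u,v\}$ becomes a soft arc $(a,b)$ of the same length and cost between two new nodes, together with hard arcs of length $0$ from $u$ and $v$ to $a$ and from $b$ to $u$ and $v$. For vertex cuts, make all arcs hard and split each deletable vertex into a soft arc of length $0$.

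(2) There is an approximation-preserving reduction from DAG vertex deletion to the bootstrap problem~\cite[Section~3]{BLMZ}.

(3) We are given partially ordered jobs and a deadline, which we may take to be an integer. Each job has options with delays $\tau_1<\dots<\tau_r$ and costs $c_1>\dots>c_r\ge0$. We must choose the cheapest options such that the total delay of every chain is at most the deadline. Let $\tau(v)$ be the largest delay of job $v$. Let $h(v)$ be the largest sum of $\tau(\cdot)$ over a chain that ends at $v$, and let $h^*=\max_vh(v)$.

Create hard arcs $(s,v^-)$ of length $h(v)-\tau(v)$, hard arcs $(v^+,t)$ of length $h^*-h(v)$, and, for $u\prec v$, hard arcs $(u^+,v^-)$ of length $h(v)-\tau(v)-h(u)$. Following Skutella's decomposition of jobs~\cite{Skutella}, join $v^-$ to $v^+$ by a hard arc of length $\tau_r-\tau_1$ and, for $k=2,\dots,r$, by a soft arc of length $\tau_r-\tau_k$ and cost $c_{k-1}-c_k$. Only the shortest remaining arc from $v^-$ to $v^+$ matters. Making its length $\tau_r-\tau_k$ costs $c_k-c_r$ and corresponds to choosing option $k$.

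The shortest path along a chain then has length $h^*$ minus the total delay of the chain. We take as target $h^*$ minus the deadline; if this is not positive, the cheapest options are feasible. The original objective exceeds the LBC objective by a nonnegative constant, so the approximation factor is preserved.
\end{proof}

\appendix
\section{Proofs of the Facts}\label{app:facts}

\begin{proof}[Proof of Fact~\ref{fact:delta}]
The function $z\mapsto\min\{B_j,z_+\}$ is subadditive. The triangle inequality for $r,u,v$ follows by taking expectations over the four labels $f_p,f_r,f_u,f_v$.

On a soft arc $e=(u,v)$, we have $(X_v-X_u)_+\le(f_v-f_u)_+$, which is nonzero with probability at most $x_e$. For $j<d$, the truncation is at $B_j=D_j$. For $j=d$, the parallel hard arc and the range of the labels give $f_v-f_u\le\min\{J,\Delta\}\le D_d$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:phi}]
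Clearly $\varphi(z)\ge z_+$. The increment $\varphi(z+1)-\varphi(z)$ equals $\varphi(z)/\beta\le1$ for $z<0$, and it equals $1\le\varphi(z)/\beta$ for $z\ge0$. So it lies in $[0,1]$, and $\varphi(z+1)\le e^{1/\beta}\varphi(z)$.

Since $\beta\ge1$, we have $(1+1/\beta)^\beta\ge2$, and so $\varphi(-P\beta)\le\beta2^{-P}\le\beta N^{-10}$. On the other hand, $i\ge1$ gives $\lambda\ge\Lambda^{1-m}\ge1/N$. Hence $\sigma=\lambda\beta/(\Lambda P^4)\ge\beta N^{-4}$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:stair}]
The function $\St_\theta$ is continuous. It has slope $\Lambda$ on the intervals $\theta+\sigma k+[0,\sigma/\Lambda]$, for integers $k$, and slope $0$ elsewhere. It agrees with the identity at the points $\theta+\sigma k$. This gives the first three properties.

If $z\le y$, both penalties vanish, so let $z>y$. The difference $\St_\theta(z)-z$ is a $\sigma$-periodic function of $z-\theta$. Hence the expectation of $\St_\theta(z)-\St_\theta(y)$ is $z-y$. This quantity is positive only if $[y,z]$ meets an interval of slope $\Lambda$, which has probability at most $1/\Lambda+(z-y)/\sigma$. So the expected penalty is at most
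\[w\Bigl(\frac1\Lambda+\frac{z-y}{\sigma}\Bigr)+\kappa_i(z-y)=w_{i-1,j}+(\kappa_i+P^3)(z-y)=\pen_{i-1,j}(z-y).\qedhere\]
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:T}]
Let $y=\log_\Lambda J$ and $M=3\log_\Lambda N$. Then $d\le y\le M$ and $m+d\le M\le P/5$. Hence $2\gamma^{m+d}\le2e^{6/5}\le7$. The function $z\mapsto(eM/z)^z$ is increasing and at least $1$ on $(0,M]$. Therefore
\[\binom{m+d}{d}\le\Bigl(\frac{eM}{y}\Bigr)^{y}=\Bigl(\frac{3e\log N}{\log J}\Bigr)^{y}\le\Bigl(\frac{2\log N}{\log J}\Bigr)^{4y}=2^{4\rho^2/\log\Lambda}\le2^{4\rho}.\qedhere\]
\end{proof}

\end{document}
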